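\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\ph}{\hat p}
\newcommand{\qh}{\hat q}

\begin{document}
\title[Large solutions of the Einstein--Boltzmann system]{Global solutions of the Einstein--Boltzmann system with large surface symmetric data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Einstein--Boltzmann system for massive particles in spherical, plane and hyperbolic symmetry, for data of any size and for any Knudsen number. The cross-section is bounded and vanishes at least linearly at zero relative momentum. We prove that a smooth solution continues past every point whose past has finite volume and symmetry orbits of area bounded away from zero and infinity. As consequences, all expanding plane or hyperbolic symmetric cosmologies with $\Lambda\ge0$ are future geodesically complete, and spherically symmetric collapse has a complete future null infinity once a trapped sphere is present. Without gravity the proof also covers hard spheres: plane symmetric solutions of the special relativistic Boltzmann equation are globally smooth, and spherically symmetric ones can first become singular only at the center.
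\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

The Einstein--Boltzmann system (EB below) describes a gas whose particles follow the geodesics of a spacetime, exchange momentum in binary collisions, and are the source of the curvature. The unknowns are a Lorentzian metric $g$ and a density $F\ge0$ on the mass shell. The equations are
\begin{equation}\label{EB}
\mathrm{Ric}-\tfrac12(\mathrm{tr}_g\mathrm{Ric})\,g+\Lambda g=8\pi G\,T[F],\qquad
\mathcal L F=\frac1\varepsilon\,\mathcal C(F,F).
\end{equation}
Here $\mathcal L$ generates the geodesic flow, $\mathcal C$ is the collision operator, $T[F]$ is the energy-momentum tensor, and $\varepsilon>0$ is the \emph{Knudsen number}. We allow any $\Lambda\in\R$ and any $G\ge0$. When $G=0$, the system is the relativistic Boltzmann equation on a vacuum background.

For small $\varepsilon$ the gas should behave like a perfect fluid. Speck and Strain \cite{SS} proved this in Minkowski space, on time intervals where the fluid is smooth. Smooth fluid solutions form shocks \cite{ChrShock,RS}. It is observed in \cite{SS} that this is an obstacle to a global theory, because the kinetic solution might break down along with the fluid. The question matters even more when $G>0$. A matter model that develops singularities of its own, at spheres of positive area, does not allow one to follow a smooth solution through gravitational collapse or cosmological expansion. Collisionless matter has no such singularities \cite{DR1,DR2}. We prove that in spherical, plane and hyperbolic symmetry a colliding gas has none either, however small $\varepsilon$ is and however large the data are. To our knowledge, this gives the first global theorems for large, spatially inhomogeneous solutions of the EB system.

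The collisionless theory rests on three facts: $F$ is constant along geodesics, each particle keeps its angular momentum, and the momentum support stays compact. Collisions destroy all three. Our proof replaces them by the following steps.

\begin{enumerate}
\item The Einstein equations and the conservation of energy-momentum bound the Christoffel symbols, with no information on the momentum support (Lemma \ref{L:metric}).
\item If $Y$ is a weighted supremum of $F$, the weighted gain term is at most $Y(\frac12\nu+C\nu_\parallel)$ (Lemma \ref{L:gain}). Here $\nu$ is the collision frequency, so the first part is absorbed by the loss term. The frequency $\nu_\parallel$ counts a collision partner only to the extent that it crosses the particle in the direction orthogonal to the symmetry orbits.
\item Up to integrable errors, $\nu_\parallel$ is the derivative along the geodesic flow of a bounded interaction potential. Together with the $H$-theorem, this shows that the integral of $\nu_\parallel$ along \emph{every} geodesic is small near a would-be singularity (Lemma \ref{L:interaction}).
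\end{enumerate}

\subsection{Notation and conventions}
The speed of light and the rest mass are $1$. For $p=(p^1,p_\perp)\in\R\times\R^2$ we put $p^0=\sqrt{1+|p|^2}$, $P=(p^0,p)$ and $\ph=p^1/p^0$. A dot between four-vectors is the Minkowski product of signature $(-,+,+,+)$. The \emph{transverse mass} $\mu_p$, the \emph{rapidity} $y_p$ and the unit vector $n_p\in\R^3$ are defined by
\begin{equation}\label{rap}
\mu_p=\sqrt{1+|p_\perp|^2},\qquad (p^0,p^1)=\mu_p(\cosh y_p,\sinh y_p),\qquad n_p=\frac{(p_\perp,1)}{\mu_p}.
\end{equation}
We write $|H|_\ell=\sup_p(p^0)^\ell|H(p)|$. A function of $(t,x,p)$ is called \emph{smooth} if it is $C^\infty$ and all of its derivatives decay faster than any power of $p^0$, locally uniformly in $(t,x)$. Subscripts $t,x,u,v$ on $r,\phi,\psi,R,\chi$ denote partial derivatives. The constants $c,C>0$ may change from line to line.

\subsection{Lorentzian geometry and the mass shell}
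Let $(\Sigma_k,\gamma_k)$ be a closed surface of constant curvature $k\in\{1,0,-1\}$. A \emph{surface symmetric} metric has the form
\begin{equation}\label{metric}
g=\Omega^2(-dt^2+dx^2)+r^2\gamma_k=-\Omega^2\,du\,dv+r^2\gamma_k,\qquad u=t-x,\quad v=t+x,
\end{equation}
where $\Omega=e^\phi$ and $r=e^\psi$ depend only on $(t,x)$. We describe momenta by their components in an orthonormal frame that begins with $\Omega^{-1}\partial_t$ and $\Omega^{-1}\partial_x$. The density $F(t,x,p)$ is required to depend on $p_\perp$ only through $|p_\perp|$. With $t$ as parameter, the geodesic flow is generated by $\X=\partial_t+\ph\,\partial_x+K\cdot\nabla_p$, where
\begin{equation}\label{K}
K^1=-\phi_xp^0-\phi_tp^1+\psi_x\frac{|p_\perp|^2}{p^0},\qquad K_\perp=-(\psi_t+\ph\,\psi_x)\,p_\perp .
\end{equation}
Integral curves of $\X$ are called \emph{characteristics}. The flow preserves the measure $\Theta\,dx\,dp$ with $\Theta=\Omega r^2$. That is,
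\begin{equation}\label{liouville}
\Theta\,\X H=\partial_t(\Theta H)+\partial_x(\ph\,\Theta H)+\mathrm{div}_p(K\Theta H).
\end{equation}

For a point $z=(\bar t,\bar x)$ with $\bar t\ge0$, let $\Delta(z)=\{t\ge0,\ |x-\bar x|\le\bar t-t\}$ be its closed backward triangle. For an interval $I$, let $\D(I)$ be the set of $z$ for which the base of $\Delta(z)$ lies in $I$. Since $|\ph|<1$, a backward characteristic that starts in a triangle stays in it.

\subsection{Hypotheses on the collision kernel}
For two momenta $p,q$ put $\Pi=P+Q$ and
\[
\varrho(p,q)^2=(P-Q)\cdot(P-Q)=-2(P\cdot Q+1),\qquad s=-\Pi\cdot\Pi=4+\varrho^2 .
\]
The post-collisional four-momenta are $P'=\frac12(\Pi+\varrho\omega)$ and $Q'=\frac12(\Pi-\varrho\omega)$, where $\omega$ runs over the unit sphere of the Euclidean space $\Pi^\perp$. The scattering angle is given by $\varrho\cos\vartheta=\omega\cdot(P-Q)$. We set
\begin{align*}
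\Q^+(F,H)(p)&=\iint\frac{\varrho\sqrt s}{p^0q^0}\,\sigma(\varrho,\vartheta)\,F(p')H(q')\,d\omega\,dq,\\
\nu[F](p)&=\iint\frac{\varrho\sqrt s}{p^0q^0}\,\sigma(\varrho,\vartheta)\,F(q)\,d\omega\,dq,
\end{align*}
and $\Q(F,F)=\Q^+(F,F)-\nu[F]F=\mathcal C(F,F)/p^0$. The Boltzmann equation becomes
\begin{equation}\label{B}
\X F=\varepsilon^{-1}\Omega\,\Q(F,F).
\end{equation}
We use the standard properties of $\Q$ found in \cite{dG}. The measure $\frac{\varrho\sqrt s}{p^0q^0}\sigma\,d\omega\,dq\,dp$ is invariant under the exchange of $(p,q)$ with $(p',q')$. Hence $\Q(F,F)$ is orthogonal to $1,p,p^0$, and the $H$-theorem holds.

\medskip
\noindent\textbf{Hypotheses on the collision kernel.} \emph{There are a measurable function $\sigma_0\ge0$ and constants $A\ge1$, $d\ge0$ such that}
\begin{gather}
\sigma_0(\varrho)\le\sigma(\varrho,\vartheta)\le A\sigma_0(\varrho),\qquad\sigma_0\le A,\qquad\sigma_0(\lambda\varrho)\le A\lambda^d\sigma_0(\varrho)\quad(\lambda\ge1);\tag{H1}\\
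\text{\emph{if }}G>0,\text{\emph{ then also }}\sigma_0(\varrho)\le A\varrho .\tag{H2}
\end{gather}

Hard spheres, $\sigma=\mathrm{const}$, satisfy (H1). The cross-sections $\sigma=\varrho^as^{-b/2}$ with $b\ge a\ge1$ satisfy both conditions. Among them is $\sigma=\varrho/\sqrt s$, which tends to the hard sphere cross-section at high energy and belongs to the class treated in \cite{SS}. If $\sigma$ satisfies the hypotheses, then so does $\sigma/\varepsilon$. We therefore take $\varepsilon=1$ in all proofs. We also fix
\[
d_1=1+d/2,\qquad\ell_0=d_1+1+128A^2 .
\]

\subsection{The energy-momentum tensor and the Einstein equations}
The nonzero components of $T=\int P\otimes P\,F\,dp/p^0$ are $T_{uu}$, $T_{vv}$, $T_{uv}$, and a multiple of $\gamma_k$ whose trace we call $T_\perp$:
\begin{align*}
T_{uu}&=\frac{\Omega^2}4\int(p^0+p^1)^2F\frac{dp}{p^0},&T_{vv}&=\frac{\Omega^2}4\int(p^0-p^1)^2F\frac{dp}{p^0},\\
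T_{uv}&=\frac{\Omega^2}4\int\mu_p^2\,F\frac{dp}{p^0},&T_\perp&=\int|p_\perp|^2F\frac{dp}{p^0}.
\end{align*}
They are non-negative, $\Omega^2T_\perp\le4T_{uv}$, and $T(X,X)\ge0$ for every vector $X$. Equation \eqref{B} implies that $T$ is divergence free, for any metric \eqref{metric}. For a divergence free tensor with this symmetry we have
\begin{equation}\label{cons}
\partial_u(r^2T_{vv})+\partial_v(r^2T_{uv})=2\phi_v\,r^2T_{uv}-\tfrac12\Omega^2rr_v\,T_\perp ,
\end{equation}
and the same identity with $u$ and $v$ exchanged.

Put $R=r^2$ and $\chi=\phi+\psi/2$. The Einstein equations (see for instance \cite{DR2}) consist of the evolution equations
\begin{align}
R_{uv}&=\tfrac12(\Lambda R-k)\Omega^2+8\pi G\,R\,T_{uv},\label{ER}\\
\chi_{uv}&=\tfrac18(\Lambda+k/R)\Omega^2-2\pi G\,T_{uv}-\pi G\,\Omega^2T_\perp,\label{Echi}
\end{align}
and the constraints
\begin{equation}\label{Ray}
\partial_u(\Omega^{-2}r_u)=-4\pi G\,r\,\Omega^{-2}T_{uu},\qquad\partial_v(\Omega^{-2}r_v)=-4\pi G\,r\,\Omega^{-2}T_{vv}.
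\end{equation}

\subsection{Statement of main results}
The hypotheses on the collision kernel are assumed throughout, and $\varepsilon>0$ is arbitrary.

\medskip
\noindent\textbf{Initial data for the EB system.} \emph{Initial data on an open interval $I$ are smooth values of $\phi,\phi_t,\psi,\psi_t$ and $F\ge0$ at $t=0$ that satisfy \eqref{Ray}, with $r_{tt}$ computed from \eqref{ER}.}

\begin{theorem}[Local existence for the EB system]\label{T:local}
Given initial data on $I$, let $\U$ be the set of $z\in\D(I)$ such that $\Delta(z)$ carries a smooth solution with these data. Then $\U$ is open in $\D(I)$ and contains $\{0\}\times I$. The solutions on the triangles are unique, and they define one smooth solution on $\U$.
\end{theorem}

We call $\U$ the \emph{maximal development}. A point $z\in\D(I)\setminus\U$ is a \emph{first singularity} if $\Delta(z)\setminus\{z\}\subset\U$. If $z\in\D(I)\setminus\U$, then $\Delta(z)$ contains a first singularity: take a point of the compact set $\Delta(z)\setminus\U$ with least $t$. Our main theorem restricts where first singularities can occur.

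\begin{theorem}[Extension principle]\label{T:main}
Let $z\in\D(I)$, and suppose that $\Delta^\circ=\Delta(z)\setminus\{z\}$ is contained in $\U$. If
\begin{equation}\label{hyp}
0<\inf_{\Delta^\circ}r\le\sup_{\Delta^\circ}r<\infty\qquad\text{and}\qquad\iint_{\Delta^\circ}(|k|+|\Lambda|)\,\Omega^2\,du\,dv<\infty,
\end{equation}
then $z\in\U$.
\end{theorem}

Nothing is assumed about the gas in \eqref{hyp}. This makes it possible to verify \eqref{hyp} from the Einstein equations alone, as we do in the next two theorems.

\begin{theorem}[Expanding cosmologies]\label{T:cosmo}
Let $k\le0$ and $\Lambda\ge0$. Take any initial data on $\R$ that are periodic in $x$ and expanding, in the sense that $r_u>0$ and $r_v>0$. Then $r\to\infty$ along every future inextendible causal curve of $\U\times\Sigma_k$, and this spacetime is future causally geodesically complete.
\end{theorem}

\begin{theorem}[Gravitational collapse]\label{T:bh}
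Let $k=1$, $\Lambda=0$ and $I=(x_-,\infty)$. Assume that $r_u<0$ at $t=0$. Assume also that for $x\ge x_0$ the data are those of the Schwarzschild solution of mass $M_\infty>0$, with $F=0$, $t$ the static time and $x$ the tortoise coordinate.
\begin{enumerate}
\item Near any first singularity, all spheres are trapped, that is, $r_v<0$. As the singularity is approached from its past, $r\to0$ and the Kretschmann scalar tends to infinity.
\item Suppose that $r_v(z_*)\le0$ for some $z_*\in\U$. Then $r\le r(z_*)$ in the causal future of $z_*$, and future null infinity is complete in the sense of \cite{ChrWCC}. More precisely, let $u_0=-x_0$. Then the affine length of the null geodesic that leaves $(u_0,v)$ with tangent $\partial_u$ tends to infinity as $v\to\infty$.
\end{enumerate}
\end{theorem}

Part (2) is the weak cosmic censorship conjecture for this class of solutions. The normalization is the usual one, since $\partial_u$ is parallel along $\{u=u_0\}$. Finally, we record what Theorem \ref{T:main} says without gravity.

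\begin{corollary}\label{C:flat}
Let $G=0$, and let $\sigma$ satisfy \emph{(H1)}, as hard spheres do.
\begin{enumerate}
\item In Minkowski space, every smooth datum $F\ge0$ that depends on only one space coordinate launches a unique global smooth solution.
\item A spherically symmetric solution in Minkowski space that is smooth for $t<\bar t$ extends smoothly across $\{t=\bar t\}$, except possibly at the center.
\item Every smooth spherically symmetric datum $F\ge0$ on a static slice of the Schwarzschild exterior launches a smooth solution on the whole future of that slice in the exterior.
\end{enumerate}
\end{corollary}

\begin{remark}
The constraints do not limit the size or the spatial variation of the gas. In Theorem \ref{T:cosmo}, for example, take any smooth periodic $F\ge0$ that is even in $p^1$, and put $\Omega=r=r_t=1$ at $t=0$. The two constraints then coincide, and they are solved by $\phi_t=2(r_{uv}+4\pi G\,T_{uu})$.
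\end{remark}

\begin{remark}
We do not prove Theorem \ref{T:main} for hard spheres when $G>0$. The following heuristic shows why (H2) appears. A cold self-gravitating sheet of thickness $h$ and fixed surface density has density of order $h^{-1}$ and thermal speed of order $h^{1/2}$. If $\sigma\sim\varrho^a$ near $0$, its collision frequency is of order $h^{(a-1)/2}$. This stays bounded as $h\to0$ exactly when $a\ge1$.
\end{remark}

\begin{remark}
Our bounds depend on $\varepsilon$. They show that the kinetic solution survives the formation of a shock, but they do not identify its limit as $\varepsilon\to0$ afterwards. We also make no claim about the center of symmetry. There the Newtonian equation with very hard potentials is known to blow up \cite{JSWZZ}.
\end{remark}

\subsection{Historical background}
In Minkowski space, the relativistic Boltzmann equation has global renormalized solutions for large data \cite{DE}. It has global classical solutions near equilibrium \cite{GS93} and near vacuum; see \cite{CL,HLPZ} for recent work. The hydrodynamic limit of \cite{SS} was extended in \cite{GX,WX}, still for smooth flows. Local existence for the EB system goes back to Bancel and Choquet-Bruhat \cite{BCB}, under regularity assumptions on the kernel that are discussed in \cite{LR}. The global results known to us concern spatially homogeneous solutions (see \cite{LLN} and its references) or small perturbations on a prescribed spacetime \cite{STV}.

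For collisionless matter, Theorem \ref{T:main} is due to Dafermos and Rendall \cite{DR1,DR2}. Our bound for $\Omega$ follows their argument. The passage from an extension principle to the completeness of null infinity is due to Dafermos \cite{Daf}; see also Kommemi \cite{Kom}. We include a short proof adapted to our setting. Collisionless predecessors of Theorem \ref{T:cosmo} are found in \cite{ARR,Rein,TR}.

For the Newtonian Boltzmann equation in one space dimension, interaction functionals in the spirit of Glimm \cite{Glimm} were introduced by Bony \cite{Bony} and Cercignani \cite{Cer}. Cercignani combined them with the entropy production, by a comparison of gain and loss that goes back to Arkeryd \cite{Ark}. Lemma \ref{L:count} is a relativistic form of that argument. Large strong solutions for truncated kernels were constructed by Biryuk, Craig and Panferov \cite{BCP} and by Wynter \cite{Wyn}. Very recently, Zhu \cite{Zhu} proved pointwise bounds and global well-posedness for Newtonian hard spheres in one dimension. That is the closest result on the kinetic side, and part (1) of Corollary \ref{C:flat} is its relativistic counterpart. The comparison of the gain term with the collision frequency in a weighted supremum norm originates with Carleman \cite{Car}. Relativistic versions of his representation appear in \cite{JSY}. To bound second derivatives of the metric we use the splitting of derivatives of Glassey and Strauss \cite{GS86}.

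\subsection{Outline of the structure of the article}
Section \ref{S:local} proves Theorem \ref{T:local}, together with a continuation criterion. Section \ref{S:coll} contains the estimates for the collision operator. They involve only the momentum variable and do not depend on Section \ref{S:local}. Section \ref{S:ext} proves Theorem \ref{T:main}. Section \ref{S:global} deduces Theorems \ref{T:cosmo} and \ref{T:bh} and Corollary \ref{C:flat}.

\section{Local existence for the Einstein--Boltzmann system}\label{S:local}

Put $W=(R,\chi)$ and $U=(W,\partial_uW,\partial_vW)$. Equations \eqref{ER}--\eqref{Echi} have the form
\begin{equation}\label{wave}
\partial_u\partial_vW=\mathcal S(W,F):=S_0(W)+G\sum_{i=1,2}S_i(W)\int b_iF\,dp,
\end{equation}
where $b_1=1/p^0$, $b_2=|p_\perp|^2/p^0$, and the $S_i$ are $C^\infty$ on $\{R>0\}$. We call \eqref{B} together with \eqref{wave} the \emph{reduced system}.

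We differentiate in $p$ with the generators of the Lorentz group, $Z_j=p^0\partial_{p^j}$ and $Z_{ij}=p^i\partial_{p^j}-p^j\partial_{p^i}$. Let $Z$ denote any one of them. By \eqref{K},
\begin{equation}\label{KZ}
K\cdot\nabla_p=-(\phi_x+\ph\,\phi_t)Z_1-\sum_{a=2,3}\frac{p^a}{p^0}\,(\psi_tZ_a+\psi_xZ_{1a}).
\end{equation}
The $Z$ span a Lie algebra, and all $Z$-derivatives of $p/p^0$ are bounded. Hence $[\X,\partial_x]$ and $[\X,Z]$ are combinations of $\partial_x$ and the $Z$, with coefficients bounded in terms of $|\log R|$, $|U|$ and $|\partial_xU|$.

The operators $p^0\Q^+$ and $p^0\nu$ commute with Lorentz transformations. Differentiating this identity at the unit of the group gives
\begin{equation}\label{leib}
\begin{split}
Z\big(p^0\Q^+(F,H)\big)&=p^0\Q^+(ZF,H)+p^0\Q^+(F,ZH),\\
Z\big(p^0\nu[F]\big)&=p^0\nu[ZF].
\end{split}
\end{equation}
No smoothness of $\sigma$ is needed here; compare the vector field method in \cite{CL}. Lemma \ref{L:bilinear} below shows that for $\ell\ge\ell_0$,
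\begin{equation}\label{tame}
|\nu[F]|\le C|F|_{\ell_0},\qquad|\Q^+(F,H)|_\ell\le C_\ell\big(|F|_\ell|H|_{\ell_0}+|F|_{\ell_0}|H|_\ell\big).
\end{equation}
Taking suprema over the time-$t$ slice of the region under consideration, we define
\begin{align*}
\|F(t)\|_{n,\ell}&=\sum_{i+|\beta|\le n}\sup_x|\partial_x^iZ^\beta F|_\ell,\\
\E(t)&=\sup_x\big(|\log R|+|U|+|\partial_xU|\big)+\|F(t)\|_{1,\ell_0}.
\end{align*}

\begin{lemma}\label{L:local}
For every $\E_0$ there is $t_*>0$ with the following property. Smooth data on a compact interval $I'$, with $F\ge0$ and $\E(0)\le\E_0$, launch a unique smooth solution of the reduced system on $\D(I')\cap\{t\le t_*\}$, and $F\ge0$ there.
\end{lemma}

\begin{proof}
Let $W^0$ solve $\partial_u\partial_vW^0=0$ with the given data, and let $F^0$ be the initial density. Define further iterates, with the given data, by
\[
\partial_u\partial_vW^{j+1}=\mathcal S(W^j,F^j),\qquad\big(\X^j+\Omega^j\nu[F^j]\big)F^{j+1}=\Omega^j\Q^+(F^j,F^j),
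\]
where $\X^j$ and $\Omega^j$ are built from $W^j$. Both equations are solved by integration along curves. The iterates are smooth, and $F^j$ is non-negative and keeps its symmetry in $p_\perp$. Since $|K|\le Cp^0$, the weight $(p^0)^\ell$ changes at a bounded relative rate along characteristics.

Put $E^j_{n,\ell}=1+\sum_{i\le n}\sup_x|\partial_x^iU^j|+\|F^j\|_{n,\ell}$. Apply $\partial_x^iZ^\beta$ with $i+|\beta|\le n$ to the equations, and use \eqref{KZ}--\eqref{tame}. For $n\ge1$ and $\ell\ge\ell_0$ this gives
\[
E^{j+1}_{n,\ell}(t)\le C_nE_{n,\ell}(0)+C_{n,\ell}\int_0^t\big(E^j_{n,\ell}+E^{j+1}_{n,\ell}\big)\,dt' .
\]
For $n=1$, the constant $C_{1,\ell}$ depends only on $\ell$ and on bounds for $|\log R^j|$ and $E^j_{1,\ell_0}$. For $n\ge2$ it depends also on bounds for $E^j_{n-1,\ell}$ and $E^{j+1}_{n-1,\ell}$, because no product contains two factors of order $n$.

Take first $(n,\ell)=(1,\ell_0)$. By induction on $j$, there is $t_*=t_*(\E_0)$ such that $|\log R^j|$ and $E^j_{1,\ell_0}$ are bounded on $[0,t_*]$, uniformly in $j$. The remaining inequalities are then linear. Gronwall's inequality and induction on $n$ bound every $E^j_{n,\ell}$ on the same interval, uniformly in $j$.

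Let $e^j=\sup_x|U^{j+1}-U^j|+\|F^{j+1}-F^j\|_{0,\ell_0}$. By \eqref{KZ}, \eqref{tame} and the bound for $\|F^j\|_{1,\ell_0}$, we have $e^j(t)\le C\int_0^t(e^{j-1}+e^j)\,dt'$. Thus $\sum_je^j$ converges uniformly, and the iterates converge to a solution. It is smooth, by the uniform bounds and because the equations determine the time derivatives. The same difference estimate gives uniqueness.
\end{proof}

The constraints propagate. Indeed, consider the difference $\widetilde T$ of the two sides of the Einstein equations. It is divergence free by the Bianchi identity and \eqref{B}. The reduced system says that $\widetilde T_{uv}=\widetilde T_\perp=0$. So \eqref{cons} gives $\partial_u(r^2\widetilde T_{vv})=\partial_v(r^2\widetilde T_{uu})=0$, and both components vanish if they do initially.

\begin{lemma}\label{L:cont}
Let $z=(\bar t,\bar x)\in\D(I)$ with $\bar t>0$. Suppose that a smooth solution exists on $\Delta(z)\setminus\{z\}$, and that $\E$ is bounded there. Then a smooth solution exists on $\Delta(\bar t+\delta,\bar x)$ for some $\delta>0$.
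\end{lemma}

\begin{proof}
Let $\E\le\E_0-1$. Take $t_*$ from Lemma \ref{L:local}, and decrease it so that $\bar t/t_*$ is not an integer. Suppose that $jt_*<\bar t$ and that the solution exists on $\Delta(\bar t+\delta,\bar x)\cap\{t\le jt_*\}$ for some $\delta>0$. This is true for $j=0$. By uniqueness and continuity, after decreasing $\delta$ we have $\E\le\E_0$ on the top side of this region. Lemma \ref{L:local} then extends the solution up to $t=(j+1)t_*$. After finitely many steps we pass $t=\bar t$, and we decrease $\delta$ once more.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:local}]
Lemma \ref{L:local} shows that $\U$ contains a neighborhood of $\{0\}\times I$, and that solutions agree on overlapping triangles. Lemma \ref{L:cont} shows that $\U$ is open.
\end{proof}

\section{The collision operator}\label{S:coll}

In this section $F$ and $H$ are rapidly decaying functions of $p$ alone. We put
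\[
B(p,q)=\frac{\varrho\sqrt s\,\sigma_0(\varrho)}{p^0q^0},\qquad\nu_0[F](p)=\int B(p,q)F(q)\,dq .
\]
Since $\varrho\sqrt s=2\sqrt{(P\cdot Q)^2-1}\le4p^0q^0$, we have $B\le4A$. For $F\ge0$, (H1) gives $4\pi\nu_0\le\nu\le4\pi A\nu_0$.

\subsection{Expression for the gain term}
Fix $p$. We write $q_1,q_2$ for the two momenta whose collision produces $p$, and we put $a_i=\varrho(p,q_i)$.

\begin{lemma}\label{L:carleman}
There is a measure $d\Gamma$ on pairs $(q_1,q_2)$, symmetric under their exchange, such that
\[
|\Q^+(F,H)(p)|\le A\int|F(q_1)H(q_2)|\,d\Gamma .
\]
For fixed $q_1\ne p$, the momenta $q_2$ that occur are parametrized by $\xi=a_2^2/a_1^2\in(0,\infty)$ and an angle $\alpha\in[0,2\pi)$. The following statements hold.
\begin{enumerate}
\item $d\Gamma\le2A\,B(p,q_1)(1+\xi)^{d_1}\,d\alpha\,d\xi\,dq_1$.
\item Let $\vec q_i$ be the spatial part of $Q_i$ in a rest frame of $P$. Then $|\vec q_1|\ge a_1$. As $\alpha$ varies with $\xi$ fixed, $\vec q_2$ runs at constant speed over a circle that lies in a plane orthogonal to $\vec q_1$ and has radius at least $a_2$.
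\item If $q_1^0\le\kappa p^0$ with $\kappa<1$, then $q_2^0\ge(1-\sqrt\kappa)^2(1+\xi)\,p^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A computation in the center-of-momentum frame gives
\[
\int\Phi(p',q')\,d\omega=\frac{2\sqrt s}\varrho\iint\delta^{(4)}(P+Q-Q_1-Q_2)\,\Phi(q_1,q_2)\,\frac{dq_1}{q_1^0}\frac{dq_2}{q_2^0}.
\]
We insert this in $\Q^+$, use $\sigma\le A\sigma_0$, and integrate over $q$. The vector $X=Q_1+Q_2-P$ satisfies $X\cdot X+1=a_1^2+a_2^2-\varrho(q_1,q_2)^2$, and it has positive energy in a rest frame of $P$. We obtain the first claim, with
\[
d\Gamma=\frac{4s\,\sigma_0(\varrho)}{p^0}\,\delta(a_1^2+a_2^2-\varrho^2)\,\frac{dq_1}{q_1^0}\frac{dq_2}{q_2^0},\qquad\varrho=\varrho(q_1,q_2),\quad s=4+\varrho^2 .
\]

In a rest frame of $P$, the energy of $Q_i$ is $E_i=1+a_i^2/2$, and $|\vec q_i|=\frac12a_i\sqrt{4+a_i^2}\ge a_i$. Let $\theta$ and $\alpha$ be the polar and azimuthal angles of $\vec q_2$ about $\vec q_1$. The argument of the delta function is
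\[
2\big(|\vec q_1||\vec q_2|\cos\theta-(E_1-1)(E_2-1)\big).
\]
It vanishes for exactly one $\theta$. Since $dq_2/q_2^0=|\vec q_2|\,dE_2\,d\cos\theta\,d\alpha$ and $dE_2=\frac12a_1^2\,d\xi$, we find
\[
d\Gamma=\frac{2s\,\sigma_0(\varrho)}{p^0q_1^0}\,\frac{a_1}{\sqrt{4+a_1^2}}\,d\alpha\,d\xi\,dq_1,\qquad\varrho=a_1\sqrt{1+\xi}.
\]
Now (1) follows from $s\le(4+a_1^2)(1+\xi)$ and (H1). For (2), the squared radius of the circle is
\[
|\vec q_2|^2\sin^2\theta=\frac{2(E_2-1)(E_1+E_2)}{E_1+1}\ge2(E_2-1)=a_2^2 .
\]
For (3), note that $\varrho(p,q)/\sqrt{p^0q^0}$ is the Euclidean distance between the unit vectors $(p,1)/p^0$ and $(q,1)/q^0$ of $\R^4$. The triangle inequality gives
\[
\varrho(q_1,q_2)\sqrt{p^0}\le a_1\sqrt{q_2^0}+a_2\sqrt{q_1^0}.
\]
Dividing by $a_1\sqrt{p^0}$, we get $\sqrt{q_2^0/p^0}\ge\sqrt{1+\xi}-\sqrt{\kappa\xi}\ge(1-\sqrt\kappa)\sqrt{1+\xi}$.
\end{proof}

By symmetry, the lemma also holds with the indices $1$ and $2$ exchanged. We will say that we \emph{integrate over $q_1$} or \emph{integrate over $q_2$}, according to which version of (1) is used.

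\begin{lemma}\label{L:bilinear}
The estimates \eqref{tame} hold for every $\ell\ge\ell_0$.
\end{lemma}

\begin{proof}
The first estimate holds because $B$ is bounded and $\ell_0>3$. For the second, consider the set where $q_1^0\le p^0/4$. There $(p^0)^\ell|H(q_2)|\le4^\ell(1+\xi)^{-\ell}|H|_\ell$, by (3). Integrating over $q_1$ gives $C_\ell|H|_\ell\|F\|_{L^1}$, since $\ell>d_1+1$. The set where $q_2^0>p^0/4$ and $\xi\le1$ gives the same bound. These two sets and their mirror images under $q_1\leftrightarrow q_2$ cover all pairs.
\end{proof}

\subsection{Transversal and tangential pairs}
Let $\delta=|y_p-y_q|$. By \eqref{rap}, the relative momentum splits as
\begin{equation}\label{split}
\varrho^2=\varrho_\parallel^2+\mu_p\mu_q|n_p-n_q|^2,\qquad\varrho_\parallel(p,q)^2:=2\mu_p\mu_q(\cosh\delta-1).
\end{equation}
We also have $|p^0q^1-p^1q^0|=p^0q^0|\ph-\qh|=\mu_p\mu_q\sinh\delta$. Therefore
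\begin{equation}\label{wedge}
(p^0q^1-p^1q^0)^2=\varrho_\parallel^2\Big(\mu_p\mu_q+\frac{\varrho_\parallel^2}4\Big),\qquad\frac{\varrho_\parallel^2}{p^0q^0}=2|\ph-\qh|\tanh\frac\delta2 .
\end{equation}
Given $0<\eta<1$, we say that $q$ is \emph{$\eta$-transversal} to $p$ if $\varrho_\parallel\ge\eta\varrho$. Otherwise we say that it is \emph{$\eta$-tangential}. For $0\le\lambda\le1$ define
\[
B_\lambda(p,q)=\frac{(\qh-\ph)(y_q-y_p)}{\sqrt{\lambda^2+|y_q-y_p|^2+|n_q-n_p|^2}}\ge0,\qquad\nu^\lambda[F](p)=\int B_\lambda(p,q)F(q)\,dq .
\]
We write $B_\parallel$ and $\nu_\parallel$ for these quantities with $\lambda=1$ if $G>0$, and with $\lambda=0$ if $G=0$. The next lemma is the only place where (H2) is used.

\begin{lemma}\label{L:trans}
If $q\ne p$ is $\eta$-transversal to $p$, then $B(p,q)\le C\eta^{-3}B_\parallel(p,q)$.
\end{lemma}

\begin{proof}
Let $G>0$. Then $\varrho\sqrt s\,\sigma_0\le C\varrho^2\le C\eta^{-2}\varrho_\parallel^2$. By \eqref{wedge}, $B\le C\eta^{-2}|\ph-\qh|\tanh(\delta/2)$. Since $|n_p-n_q|\le2$, this is at most $C\eta^{-2}B_1$.

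Let $G=0$. By \eqref{wedge} and $\mu_p\mu_q\ge1$,
\[
B\le A\eta^{-2}\,\frac{\varrho_\parallel\sqrt{4+\varrho_\parallel^2}}{p^0q^0}\le2A\eta^{-2}|\ph-\qh| .
\]
By \eqref{split}, $|n_p-n_q|^2\le\min\{4,\,2\eta^{-2}(\cosh\delta-1)\}\le C\eta^{-2}\delta^2$. Hence $B_0\ge c\eta|\ph-\qh|$.
\end{proof}

Now let $\eta\le1/4$, and let $q$ be $\eta$-tangential to $p$. Then \eqref{split} gives $\varrho^2\le5\mu_p\mu_q$. So $\delta^2\le\varrho_\parallel^2/(\mu_p\mu_q)\le5/16$, and \eqref{rap} and \eqref{wedge} imply
\begin{equation}\label{tang}
\frac{q^0}{p^0}\ge\frac{\mu_q}{3\mu_p},\qquad(p^0q^1-p^1q^0)^2\le2\eta^2\varrho^2\mu_p\mu_q .
\end{equation}

\subsection{Estimates for the gain term and the collision rate}

\begin{lemma}\label{L:gain}
Let $F\ge0$ and $|F|_{\ell_0}\le Y$. Then for every $p$,
\[
(p^0)^{\ell_0}\Q^+(F,F)(p)\le Y\Big(\tfrac12\nu[F](p)+C\nu_\parallel[F](p)\Big),
\]
where $C$ depends only on $A$ and $d$.
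\end{lemma}

\begin{proof}
Write $\ell=\ell_0$ and $\kappa=\ell^{-2}$. We estimate $A(p^0)^\ell\int F(q_1)F(q_2)\,d\Gamma$.

\emph{Step 1: one particle has low energy.} Suppose that $q_1^0\le\kappa p^0$. Since $(1-1/\ell)^{-2\ell}\le16$, Lemma \ref{L:carleman}(3) gives $(p^0)^\ell F(q_2)\le16Y(1+\xi)^{-\ell}$. We integrate over $q_1$, and we double the result to account for the set where $q_2^0\le\kappa p^0$. These two sets contribute at most
\[
\frac{128\pi A^2}{\ell-d_1-1}\,Y\nu_0=\pi Y\nu_0\le\tfrac14Y\nu .
\]

\emph{Step 2: the remaining pairs.} Now $(p^0)^\ell F(q_i)\le\kappa^{-\ell}Y=CY$ for both $i$. By symmetry, at the cost of a factor $2$, we may assume that $\xi\le1$. Let $\eta\le1/4$, to be chosen below. Transversal and tangential are understood relative to $p$, with this $\eta$. Put $\mu=\mu_p$ and $\mu_i=\mu_{q_i}$. If $\xi\ge\eta$ and we integrate over $q_2$, the parameter is $1/\xi\in[1,1/\eta]$, so its integral costs $C\eta^{-d_1-1}$. The following six cases cover all pairs.

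\begin{enumerate}
\item[(a)] $\xi\le\eta$. Integrating over $q_1$ gives $C\eta Y\nu_0$.
\item[(b)] $q_1$ is transversal. Integrating over $q_1$ and using Lemma \ref{L:trans} gives $C\eta^{-3}Y\nu_\parallel$.
\item[(c)] $\xi\ge\eta$ and $q_2$ is transversal. Integrating over $q_2$ gives $C\eta^{-d_1-4}Y\nu_\parallel$.
\item[(d)] $q_2$ is tangential and $\mu_2>\mu/\eta$. By \eqref{tang}, $(p^0)^\ell F(q_2)\le(3\eta)^\ell Y$. Integrating over $q_1$ gives $C\eta^\ell Y\nu_0$.
\item[(e)] $\xi\ge\eta$, $q_1$ is tangential and $\mu_1>\mu/\eta$. In the same way, integrating over $q_2$ gives $C\eta^{\ell-d_1-1}Y\nu_0$.
\item[(f)] Both momenta are tangential, and $\mu_1,\mu_2\le\mu/\eta$.
\end{enumerate}

In case (f), consider the linear form $L(X)=p^0X^1-p^1X^0$. It vanishes on $P$, and its Minkowski square is $\mu^2$. So in a rest frame of $P$ we have $L(X)=\mu\,e\cdot\vec X$ for some unit vector $e\in\R^3$. By \eqref{tang},
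\[
|e\cdot\vec q_i|\le\sqrt{2\eta}\,a_i\qquad(i=1,2).
\]
Since $|\vec q_1|\ge a_1$, the component of $e$ orthogonal to $\vec q_1$ has length at least $\sqrt{1-2\eta}\ge1/\sqrt2$. By Lemma \ref{L:carleman}(2), for fixed $q_1$ and $\xi$ we have
\[
e\cdot\vec q_2=c_0+c_1\cos(\alpha-\alpha_0),\qquad c_1\ge a_2/\sqrt2 .
\]
Thus $\cos(\alpha-\alpha_0)$ lies in a fixed interval of length $4\sqrt\eta$. This confines $\alpha$ to a set of measure at most $C\eta^{1/4}$. Integrating over $q_1$ gives $C\eta^{1/4}Y\nu_0$.

We now choose $\eta$ so small that (a), (d), (e) and (f) together contribute at most $\frac14Y\nu$.
\end{proof}

Define the entropy production functional
\[
\mathcal P[F]=\iiint B(p,q)\Big(\sqrt{F(p')F(q')}-\sqrt{F(p)F(q)}\Big)^2d\omega\,dq\,dp .
\]
We have $\sigma\ge\sigma_0$ and $(\sqrt a-\sqrt b)^2\le\frac14(a-b)\log(a/b)$. So if $F>0$ and $|\log F|\le Cp^0$, the $H$-theorem gives
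\begin{equation}\label{H}
\mathcal P[F]\le-\int\Q(F,F)\log F\,dp .
\end{equation}

\begin{lemma}\label{L:count}
For $F\ge0$ we have $\int F\,\nu[F]\,dp\le C\int F\,\nu_\parallel[F]\,dp+C\,\mathcal P[F]$.
\end{lemma}

\begin{proof}
Fix $p\ne q$. By \eqref{rap} and \eqref{split}, applied to the outgoing pair,
\[
\Pi_\parallel^2:=(\Pi^0)^2-(\Pi^1)^2=(\mu_{p'}+\mu_{q'})^2+\varrho_\parallel(p',q')^2 .
\]
Thus \eqref{wedge} gives $|p'^0q'^1-p'^1q'^0|\le\frac12\Pi_\parallel\,\varrho_\parallel(p',q')$. On the other hand,
\[
|p'^0q'^1-p'^1q'^0|=\tfrac12\varrho\,|\Pi^0\omega^1-\Pi^1\omega^0|=\tfrac12\varrho\,\Pi_\parallel\,|e\cdot\omega|
\]
for a unit vector $e\in\Pi^\perp$ that does not depend on $\omega$. Hence $\varrho_\parallel(p',q')\ge\varrho\,|e\cdot\omega|$. So for at least half of all $\omega$, the outgoing pair is $\frac12$-transversal. Let $\mathcal G$ be the set of such triples $(p,q,\omega)$. Then
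\begin{align*}
\int F\nu[F]\,dp&\le2A\iiint_{\mathcal G}B\,F(p)F(q)\,d\omega\,dq\,dp\\
&\le4A\iiint_{\mathcal G}B\,F(p')F(q')\,d\omega\,dq\,dp+4A\,\mathcal P[F].
\end{align*}
In the last integral we exchange $(p,q)$ with $(p',q')$. It becomes an integral of $B\,F(p)F(q)$ over $\frac12$-transversal pairs $(p,q)$, and Lemma \ref{L:trans} applies.
\end{proof}

\section{The extension principle}\label{S:ext}

In this section we assume the hypotheses of Theorem \ref{T:main}. We write $z=(\bar t,\bar x)$ with $\bar t>0$. For $t<\bar t$, let $I_t=[\bar x-\bar t+t,\,\bar x+\bar t-t]$ be the slice of $\Delta^\circ$ at time $t$. Constants may depend on the data, on $z$ and on the bounds in \eqref{hyp}, but not on $t$. The theorem follows from three estimates, which are proved in the order in which we state them.

\begin{lemma}[Metric estimate]\label{L:metric}
The functions $|\log R|$ and $|U|$ are bounded on $\Delta^\circ$. If $G=0$, then so is $|\partial_xU|$.
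\end{lemma}

\begin{lemma}[Interaction estimate]\label{L:interaction}
Let $\iota(t_0)$ be the supremum of $\int\nu_\parallel[F]\,dt$ over all segments of characteristics contained in $\Delta^\circ\cap\{t\ge t_0\}$. Then $\iota(t_0)\to0$ as $t_0\uparrow\bar t$.
\end{lemma}

\begin{lemma}[$L^\infty$ estimate]\label{L:sup}
The function $|F(t,x,\cdot)|_{\ell_0}$ is bounded on $\Delta^\circ$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Lemma \ref{L:cont}, it suffices to bound $\E$. Lemmas \ref{L:metric} and \ref{L:sup} show that $\partial_u\partial_vW=\mathcal S$ is bounded. We next bound $\partial_v^2W$. Since $\partial_t+\ph\,\partial_x=(1-\ph)\partial_u+(1+\ph)\partial_v$, equation \eqref{B} and an integration by parts in $p$ give
\[
\partial_v\!\int b_iF\,dp=-\partial_u\!\int\frac{1-\ph}{1+\ph}\,b_iF\,dp+\int\Big[\frac{b_i\,\Omega\,\Q(F,F)}{1+\ph}+F\,\mathrm{div}_p\Big(\frac{b_iK}{1+\ph}\Big)\Big]dp .
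\]
We have $1\pm\ph\ge\frac12(p^0)^{-2}$. So the coefficients of $F$ and $\Q(F,F)$ in the integrals on the right are at most $C(p^0)^5$. As $\ell_0>8$, these integrals are bounded, by Lemma \ref{L:sup} and \eqref{tame}. It follows that
\[
\partial_u(\partial_v^2W)=\partial_v\mathcal S=\partial_uP_1+P_2
\]
with bounded functions $P_1$ and $P_2$. Integration in $u$ from the initial line bounds $\partial_v^2W$. The bound for $\partial_u^2W$ is symmetric. Hence $\partial_xU$ is bounded.

Finally, apply $\partial_x$ and the $Z$ to \eqref{B}. The commutators with $\X$ now have bounded coefficients. By \eqref{leib}, \eqref{tame} and Lemma \ref{L:sup}, the differentiated collision term is at most $C\|F\|_{1,\ell_0}$ in the norm $|\cdot|_{\ell_0}$. Integration along characteristics gives
\[
\|F(t)\|_{1,\ell_0}\le C+C\int_0^t\|F(t')\|_{1,\ell_0}\,dt' ,
\]
and Gronwall's inequality completes the proof.
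\end{proof}

\begin{proof}[Proof of Lemma \ref{L:metric}]
For $z'\in\Delta^\circ$, d'Alembert's formula reads
\[
W(z')=W^{\mathrm{free}}(z')+\iint_{\Delta(z')}\mathcal S\,du\,dv,
\]
where $W^{\mathrm{free}}$ is determined by the data and is bounded. Apply this to \eqref{ER}, use \eqref{hyp}, and let $z'\to z$. We obtain
\begin{equation}\label{Tuv}
G\iint_{\Delta^\circ}T_{uv}\,du\,dv\le C .
\end{equation}
Since $\Omega^2T_\perp\le4T_{uv}$, the right side of \eqref{Echi} is then integrable. So $\chi$ is bounded, and $\Omega$ is bounded above and away from zero.

Fix a point of $\Delta^\circ$ with null coordinates $(u_1,v_1)$. For $-u_1\le v\le v_1$ put
\[
f(v)=\int_{-v}^{u_1}r^2T_{uv}(u,v)\,du .
\]
Integrating \eqref{ER} and \eqref{Echi} in $u$ gives
\begin{equation}\label{dvW}
|\partial_vW(u,v)|\le C\big(1+Gf(v)\big)\qquad(-v\le u\le u_1).
\end{equation}
The same bound holds for $\phi_v$ and $r_v$. Now integrate \eqref{cons} over the triangle with apex $(u_1,v)$. The flux of $T_{vv}$ through $\{u=u_1\}$ is non-negative, so we may drop it. Using $\Omega^2T_\perp\le4T_{uv}$ again, we get
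\[
f(v)\le C+C\int_{-u_1}^v\big(1+Gf(v')\big)f(v')\,dv' .
\]
By \eqref{Tuv}, $\int(1+Gf)\,dv'\le C$. So Gronwall's inequality gives $f\le C$, uniformly in $(u_1,v_1)$, and \eqref{dvW} bounds $\partial_vW$. The bound for $\partial_uW$ is symmetric. If $G=0$, then $\partial_u\partial_vW=S_0(W)$. Differentiating this equation once and integrating along null lines bounds the second derivatives.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:interaction}]
By Lemma \ref{L:metric}, $\Omega$ and $\Theta$ are bounded above and away from zero, and $|\X p^0|\le Cp^0$. For an interval $[a(t),b(t)]\subset I_t$, the identity \eqref{liouville} gives
\begin{multline}\label{balance}
\frac d{dt}\int_a^b\!\!\int\Theta H\,dp\,dx=\int_a^b\!\!\int\Theta\,\X H\,dp\,dx\\
+\int(\ph-\dot a)\,\Theta H\,dp\,\Big|_{x=a}-\int(\ph-\dot b)\,\Theta H\,dp\,\Big|_{x=b}.
\end{multline}
If $[a,b]=I_t$ and $H\ge0$, both boundary terms are non-positive.

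\emph{Step 1: particle number, energy and entropy.} Put $m(t)=\int_{I_t}\int\Theta F\,dp\,dx$. By \eqref{balance} with $H=F$, the function $m$ is non-increasing, and $-m'(t)$ is the flux of particles through the two ends of $I_t$. With $H=p^0F$, Gronwall's inequality gives $\int_{I_t}\int p^0F\,dp\,dx\le C$.

Let $J=e^{-p^0}$ and $h=F\log(F/J)-F+J\ge0$. Where $F>0$ we have
\[
\X h=\Omega\,\Q(F,F)(\log F+p^0)+(F-J)\,\X p^0 .
\]
So \eqref{balance}, \eqref{H} and the energy bound give
\begin{equation}\label{entropy}
\int_{I_t}\int h\,dp\,dx+\int_0^t\!\!\int_{I_{t'}}\mathcal P[F]\,dx\,dt'\le C .
\end{equation}
To justify this without a lower bound for $F$, apply the computation to $F+\delta J$. For fixed $t<\bar t$, this function solves \eqref{B} up to a rapidly decaying error of size $O(\delta)$. The error contributes $O(\delta|\log\delta|)$, and Fatou's lemma gives \eqref{entropy} as $\delta\to0$.

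For $\beta>e$ we have $F\le\beta J+h/(\log\beta-1)$. Hence $m(t)\le C\beta|I_t|+C/(\log\beta-1)$. Together with \eqref{entropy}, this shows that
\begin{equation}\label{small}
m_0:=m(t_0)\to0,\qquad\mathcal P_0:=\iint_{\Delta^\circ\cap\{t\ge t_0\}}\mathcal P[F]\,dx\,dt\to0\qquad(t_0\uparrow\bar t).
\end{equation}

\emph{Step 2: the interaction potential.} Put $\zeta(x,p)=(x,y_p,n_p)\in\R^5$, and let $n_\perp$ denote the first two components of $n$. From \eqref{K} we compute that $\X\zeta=V(t,\zeta)$, where the components of $V$ are
\begin{align*}
\X x&=\tanh y,\\
\X y&=-\phi_x-\phi_t\tanh y+|n_\perp|^2(\psi_x+\psi_t\tanh y),\\
\X n&=(\psi_t+\psi_x\tanh y)\big(|n_\perp|^2n-(n_\perp,0)\big).
\end{align*}
By Lemma \ref{L:metric}, $V$ is bounded on $I_t\times\R\times\{|n|\le1\}$. If $G=0$, it is also uniformly Lipschitz in $\zeta$ there.

Let $\lambda=1$ if $G>0$, and let $\lambda\in(0,1]$ be arbitrary if $G=0$. For $\zeta=(x,y,n)\in\R^5$ define $\tau(\zeta)=y/\sqrt{\lambda^2+|\zeta|^2}$. Then $|\tau|\le1$ and $|\nabla\tau(\zeta)|\le2/\sqrt{\lambda^2+|\zeta|^2}$. So in both cases
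\begin{equation}\label{force}
\big|\nabla\tau(\zeta'-\zeta)\cdot\big(V(t,\zeta')-V(t,\zeta)\big)\big|\le C,
\end{equation}
with $C$ independent of $\lambda$. The interaction potential is
\[
\Psi(t,x,p)=\int_{I_t}\int(\Theta F)(t,x',q)\;\mathrm{sgn}(x'-x)\;\tau\big(\zeta(x',q)-\zeta(x,p)\big)\,dq\,dx' .
\]
It is $C^1$, and $|\Psi|\le m(t)$.

We differentiate $\Psi$ along a characteristic $(x(t),p(t))$. To do so, we apply \eqref{balance} with $H=F\tau$ on the two subintervals of $I_t$ on either side of $x(t)$. Each of them gives the same boundary term at $x(t)$, namely $\Theta\int(\qh-\ph)\,\tau F\,dq=\Theta\,\nu^\lambda[F]$. The boundary terms at the two ends of $I_t$ are together at most $-m'(t)$ in absolute value. The terms in which $\tau$ is differentiated are at most $Cm(t)$, by \eqref{force}. For the collision term we use $\int|\Q(F,F)|\,dq\le2\int F\nu[F]\,dq$. We arrive at
\begin{equation}\label{XPsi}
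\big|\X\Psi-2\Theta\,\nu^\lambda[F]\big|\le\mathcal R(t):=-m'(t)+Cm(t)+C\int_{I_t}\int F\nu[F]\,dq\,dx' .
\end{equation}

\emph{Step 3: the number of collisions.} Fix $t_0<t_1<\bar t$, and put
\[
N=\int_{t_0}^{t_1}\!\!\int_{I_t}\int F\nu[F]\,dp\,dx\,dt .
\]
This is finite, because the solution is smooth for $t\le t_1$. We have $\int_{t_0}^{t_1}\mathcal R\,dt\le C(m_0+N)$. Apply \eqref{balance} on $I_t$ to $H=F(m_0-\Psi)\ge0$, for which
\[
\X H=(m_0-\Psi)\,\Omega\,\Q(F,F)-F\,\X\Psi .
\]
Using \eqref{XPsi} and $0\le m_0-\Psi\le2m_0$, we get
\begin{equation}\label{glimm}
\int_{t_0}^{t_1}\!\!\int_{I_t}\int F\,\nu^\lambda[F]\,dp\,dx\,dt\le Cm_0(m_0+N).
\end{equation}
Integrating \eqref{XPsi} along any segment of a characteristic with $t_0\le t\le t_1$, we also get
\begin{equation}\label{line}
\int\nu^\lambda[F]\,dt\le C(m_0+N).
\end{equation}
If $G=0$, we let $\lambda\downarrow0$ and use monotone convergence. Thus \eqref{glimm} and \eqref{line} hold with $\nu_\parallel$ in both cases.

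Lemma \ref{L:count} and \eqref{glimm} now give $N\le Cm_0(m_0+N)+C\mathcal P_0$. By \eqref{small}, $Cm_0\le\frac12$ when $t_0$ is close to $\bar t$. Then $N\le C(m_0^2+\mathcal P_0)$, uniformly in $t_1$. So \eqref{line} gives $\iota(t_0)\le C(m_0+\mathcal P_0)$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:sup}]
Put $H=(p^0)^{\ell_0}F$. For $t_0<t_1<\bar t$, let $Y<\infty$ be the supremum of $H$ over $\Delta^\circ\cap\{t_0\le t\le t_1\}$. By Lemmas \ref{L:gain} and \ref{L:metric}, in this region
\[
\X H+\Omega\nu[F]\,H\le\tfrac12Y\,\Omega\nu[F]+CY\big(\nu_\parallel[F]+1\big).
\]
We integrate along a characteristic from time $t_0$ to time $t$, with the integrating factor $\exp\int\Omega\nu$. Since $\int_{t_0}^t\Omega\nu\,\exp\big(-\int_{t'}^t\Omega\nu\big)\,dt'\le1$, we obtain
\[
Y\le\|F(t_0)\|_{0,\ell_0}+\tfrac12Y+CY\big(\iota(t_0)+\bar t-t_0\big).
\]
By Lemma \ref{L:interaction}, we can fix $t_0$ so that $C(\iota(t_0)+\bar t-t_0)\le\frac14$. Then $Y\le4\|F(t_0)\|_{0,\ell_0}$ for every $t_1<\bar t$. For $t\le t_0$ the solution is smooth on a compact set, so $H$ is bounded there as well.
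\end{proof}

\section{Global solutions}\label{S:global}

In this section, pairs such as $(u,v)$ denote null coordinates. We use Theorem \ref{T:main} in the following form. \emph{If $z\in\D(I)$ and the bounds \eqref{hyp} hold on $\Delta(z)\cap\U$, then $z\in\U$.} Otherwise $\Delta(z)$ would contain a first singularity, and Theorem \ref{T:main} would apply to it.

\subsection{Expanding cosmologies}

\begin{proof}[Proof of Theorem \ref{T:cosmo}]
Since $k\le0\le\Lambda$, equation \eqref{ER} gives $R_{uv}\ge0$. By periodicity, $R_u,R_v\ge c>0$ at $t=0$. So the same bounds hold throughout $\U$. In particular $R\ge c(1+t)$, and $r$ increases along future directed causal curves.

Suppose that $r\le r_+$ along a future inextendible causal curve. Then $t$ is bounded along the curve, so its projection to the $(t,x)$ plane converges to a point $z$. We have $z\notin\U$, since otherwise the curve would have an endpoint in $\U\times\Sigma_k$. Every interior point of $\Delta(z)$ lies in the backward triangle of some point of the curve. Hence $c\le r\le r_+$ in the interior of $\Delta(z)$, and by continuity on $\Delta(z)\cap\U$. Moreover, \eqref{ER} gives $(|k|+\Lambda)\Omega^2\le CR_{uv}$. By d'Alembert's formula, the integral of $R_{uv}$ over these backward triangles is bounded. So \eqref{hyp} holds and $z\in\U$, a contradiction. Thus $r\to\infty$ along every such curve.

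Now take a future inextendible causal geodesic, and let a dot denote the derivative with respect to an affine parameter. The quantities $m_*^2=-g(\dot\gamma,\dot\gamma)\ge0$ and $L=r^2|\dot\gamma|_{\gamma_k}$ are constant along it, and $\Omega^2\dot u\dot v=m_*^2+L^2/r^2$. The geodesic equation gives
\[
\ddot r=\Omega^2\partial_u(\Omega^{-2}r_u)\,\dot u^2+\Omega^2\partial_v(\Omega^{-2}r_v)\,\dot v^2+2r_{uv}\,\dot u\dot v+\frac{L^2}{r^3}\,g(\nabla r,\nabla r).
\]
Insert \eqref{ER} and \eqref{Ray}, and put $X=\dot u\,\partial_u-\dot v\,\partial_v$. The result is
\[
\ddot r=-4\pi G\,r\,T(X,X)+\Big(m_*^2+\frac{L^2}{r^2}\Big)\frac{\Lambda r^2-k+g(\nabla r,\nabla r)}{2r}+\frac{L^2}{r^3}\,g(\nabla r,\nabla r).
\]
Here $T(X,X)\ge0$, $g(\nabla r,\nabla r)=-4\Omega^{-2}r_ur_v<0$, and $r\ge c$. Hence $\ddot r\le Cr$, and $r$ grows at most exponentially in the affine parameter. Since $r\to\infty$, the affine parameter is unbounded.
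\end{proof}

\subsection{Gravitational collapse}

\begin{proof}[Proof of Theorem \ref{T:bh}]
By \eqref{Ray}, the function $\varpi=-\Omega^{-2}r_u$ is non-decreasing in $u$. It is positive at $t=0$, so $r_u<0$ throughout $\U$. For any $z\in\D(I)$, it follows that $r\le C$ and $\Omega^2\le-Cr_u$ on $\Delta(z)\cap\U$. Integrating in $u$ and then in $v$ gives $\iint\Omega^2\,du\,dv\le C$. So only the lower bound for $r$ in \eqref{hyp} can fail. Also by \eqref{Ray}, if $r_v\le0$ at a point, then $r_v\le0$ at all later points with the same $u$. If $r_v\ge0$ at a point, then $r_v\ge0$ at all earlier points with the same $u$.

We claim that \emph{if $z\in\D(I)$ is a limit of points $(u_j,v_j)\in\U$ at which $r_v\ge0$, then $z\in\U$.} Indeed, an interior point $(u,v)$ of $\Delta(z)$ satisfies $u<u_j$ and $v<v_j$ for large $j$. So it lies in $\U$, and
\[
r(u,v)\ge r(u_j,v)\ge r(u_j,-u_j)\ge c .
\]
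Thus \eqref{hyp} holds, and the claim follows.

\emph{Proof of (1).} Let $z$ be a first singularity. By the claim, $r_v<0$ at all points of $\U$ near $z$. By Theorem \ref{T:main}, $r$ is not bounded away from zero on $\Delta(z)\setminus\{z\}$. Since $r$ decreases in both $u$ and $v$ near $z$, it tends to zero at $z$. Let $K_0$ be the Gauss curvature of $-\Omega^2du\,dv$, and let $\nabla^2$ be the Hessian of this two-dimensional metric. The Kretschmann scalar of the warped product \eqref{metric} is
\[
4K_0^2+\frac8{r^2}\,\nabla_a\nabla_br\,\nabla^a\nabla^br+\frac4{r^4}\big(1+4\Omega^{-2}r_ur_v\big)^2 .
\]
By \eqref{Ray}, the middle term equals $64\,r^{-2}\Omega^{-4}\big((4\pi Gr)^2T_{uu}T_{vv}+r_{uv}^2\big)\ge0$. Near $z$ we have $r_ur_v>0$, so the sum is at least $4/r^4$.

\emph{Proof of (2).} Write $z_*=(u_*,v_*)$. At a point $(u,v)\in\U$ with $u\ge u_*$ and $v\ge v_*$ we have $r(u,v)\le r(u_*,v)\le r(z_*)$. This is the first assertion.

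The region $u\le u_0$ is part of the Schwarzschild exterior. Hence $u_*>u_0$, $r(u_0,v)\to\infty$ as $v\to\infty$, and $|r_u(u_0,v)|\le\frac12$. Let $M=\frac r2(1+4\Omega^{-2}r_ur_v)$ be the Hawking mass. By \eqref{ER} and \eqref{Ray},
\begin{equation}\label{mass}
\begin{split}
\partial_uM&=8\pi G\,r^2\Omega^{-2}(r_uT_{uv}-r_vT_{uu}),\\
\partial_vM&=8\pi G\,r^2\Omega^{-2}(r_vT_{uv}-r_uT_{vv}).
\end{split}
\end{equation}
Take $v>v_*$ so large that $r(u_0,v)>4M_\infty$. Let $u_1$ be the supremum of those $u\in(u_0,u_*]$ for which the segment $[u_0,u]\times\{v\}$ lies in $\U\cap\{r>4M_\infty\}$. As long as $r_v>0$ on this segment, \eqref{mass} gives $M\le M_\infty$. Therefore
\begin{equation}\label{half}
-4\Omega^{-2}r_ur_v=1-2M/r\ge\tfrac12 .
\end{equation}
So $r_v$ cannot reach zero, and \eqref{half} holds on all of $[u_0,u_1)\times\{v\}$. By the claim, $(u_1,v)\in\U$. By \eqref{half} and continuity, $r_v(u_1,v)>0$. This rules out $u_1=u_*$, since $r_v\le0$ to the future of $z_*$ on $\{u=u_*\}$. As $\U$ is open, we conclude that $r(u_1,v)=4M_\infty$.

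On the part of $\{u=u_1\}$ that precedes $(u_1,v)$ we have $r_v\ge0$, so $\partial_vM\ge0$ there. Hence $M(u_1,v)\ge M(u_1,-u_1)\ge-C$, with $C$ independent of $v$. On the segment, \eqref{Ray}, \eqref{mass} and \eqref{half} give
\[
\partial_u\log\varpi=\frac{4\pi G\,r\,T_{uu}}{-r_u}\le\frac{-2\,\partial_uM}{r(1-2M/r)}\le\frac{-\partial_uM}{M_\infty}.
\]
Thus $\varpi(u,v)\le C\varpi(u_0,v)$ for $u_0\le u\le u_1$. The vector field $\Omega^{-2}\partial_u$ is geodesic. So the affine length of the segment, with initial tangent $\partial_u$, is
\[
\int_{u_0}^{u_1}\frac{\Omega^2(u,v)}{\Omega^2(u_0,v)}\,du=\int_{u_0}^{u_1}\frac{-r_u(u,v)}{\varpi(u,v)\,\Omega^2(u_0,v)}\,du\ge\frac{r(u_0,v)-4M_\infty}{C\,|r_u(u_0,v)|}.
\]
The right side tends to infinity as $v\to\infty$.
\end{proof}

\subsection{The Boltzmann equation on a fixed background}

\begin{proof}[Proof of Corollary \ref{C:flat}]
When $G=0$, the metric does not depend on $F$. We use the following three vacuum solutions with $\Lambda=0$:
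\begin{enumerate}
\item $k=0$ and $\Omega=r=1$, with $I=\R$;
\item $k=1$, $\Omega=1$ and $r=x$, with $I=(0,\infty)$;
\item $k=1$ and $\Omega^2=1-2M_\infty/r=r_x$, with $I=\R$.
\end{enumerate}
Each is smooth on all of $\D(I)$. So \eqref{hyp} holds on every triangle, and $\U=\D(I)$. This proves (1) and (3). In (1) no symmetry in $p_\perp$ is required: that symmetry served only to derive the reduced equations, and none of the estimates uses it. For (2), take the solution at time $\bar t-\delta$ as initial data. Its development contains a neighborhood of every point at time $\bar t$ with $r>\delta$, and $\delta>0$ is arbitrary.
\end{proof}

\end{document}
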